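\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\Mod}{\textnormal{Mod}}
\newcommand{\Latt}{\textnormal{Latt}}
\newcommand{\Tf}{\textnormal{Tf}}
\newcommand{\mcal}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}

\title{Brenner's Conjecture for Tame Algebras and Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field. Let $\Lambda$ be a tame finite-dimensional $k$-algebra, or an order of tame lattice type over a complete discrete valuation domain with residue field $k$. We prove that the middle term of an almost split sequence over $\Lambda$ has at most five indecomposable summands, and that if there are five then exactly one is projective-injective. For algebras this is a conjecture of Brenner. We also show that every regular Auslander-Reiten component of $\Lambda$ is a stable tube or has the form $\Z A_\infty$, $\Z A_\infty^\infty$ or $\Z D_\infty$. Both results come from an interpretation functor, built from finitely many $\tau$-orbits, to the modules over a path algebra.

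Finally, for orders of any representation type, we show that the direct limit along a ray in a stable tube has an indecomposable pure-injective hull. This answers a question of Gregory.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed field. Bautista and Brenner \cite{BB} showed that if $\Lambda$ has finite representation type then the middle term of an almost split sequence has at most four indecomposable summands. Brenner conjectured that for tame algebras the bound is five (see \cite{PT,MPS}). In this paper we prove the conjecture, in the precise form stated in \cite{PT}.

The proof applies equally to lattices over an order in a separable algebra, when the base ring is a complete discrete valuation domain with algebraically closed residue field. So, in the next two statements, $\Lambda$ is either an algebra or such an order. In the second case almost split sequences, injectivity and tameness refer to the category of lattices.

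\medskip
\noindent
{\bfseries Theorem \ref{brenner}.} \textit{Suppose that $\Lambda$ is tame and let
$0\to X\to Y_1\oplus\dots\oplus Y_s\to Z\to 0$
be an almost split sequence with each $Y_i$ indecomposable. Then $s\leq 5$. If $s=5$ then exactly one $Y_i$ is projective-injective.}
\medskip

De la Pe\~na and Takane \cite{PT} proved this for algebras when all the $Y_i$ are directing. Malicki, de la Pe\~na and Skowro\'nski \cite{MPS} proved the bound for cycle-finite algebras. Liu \cite{LiuASS} showed, for any Artin algebra, that $s\leq 4$ when $X$ has a projective predecessor and $Z$ has an injective successor in the Auslander-Reiten quiver.

Our second result is about the shape of regular components, that is, those containing no projective or injective. By Happel, Preiser and Ringel \cite{HPR} and Zhang \cite{Zhang}, such a component is a stable tube or has the form $\Z\Delta$. Many wild quivers $\Delta$, finite and infinite, occur \cite{CBR}. Ringel \cite{Ringel} asked whether all but finitely many components of an algebra are tubes or of infinite Dynkin type. For tame algebras, Crawley-Boevey \cite{CB} showed that almost all indecomposables of each dimension lie in homogeneous tubes, but infinitely many other components may remain.

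\medskip
\noindent
{\bfseries Theorem \ref{components}(2).} \textit{If $\Lambda$ is tame then every regular component of its Auslander-Reiten quiver is a stable tube or is isomorphic to $\Z A_\infty$, $\Z A_\infty^\infty$ or $\Z D_\infty$.}
\medskip

In particular, Ringel's question has a positive answer for tame algebras. We do not decide whether $\Z A_\infty$ actually occurs.

Both theorems require us to turn a wild configuration of irreducible maps into a large family of lattices. It is natural to take cokernels of matrices of irreducible maps. The difficulty is that maps in the infinite radical may make cokernels of inequivalent matrices isomorphic. The hypotheses in \cite{PT} and \cite{MPS} restrict such maps, whereas we assume nothing about them.

We tell the cokernels apart with an interpretation functor, that is, an additive functor which commutes with products and direct limits. Gregory \cite{Gregory,Gregory2} used the functors of Maranda and of Ringel and Roggenkamp in this way, to pass from torsion-free modules over an order to modules over an Artin algebra. Ours, constructed in section \ref{S-functor}, goes to a path algebra read off from finitely many $\tau$-orbits. There are two ingredients. First, we add to each matrix a left approximation by a long finite stretch of the neighbouring $\tau$-orbits. This leaves a finite set of obstructing lattices which does not depend on the length of the stretch. Second, these obstructions disappear once a regular module over the path algebra is moved far enough by $\tau^{-1}$. The second step uses a lemma from Kerner's work \cite{Kerner} on wild tilted algebras, from which the idea of such a shift also comes. In section \ref{S-middle} we deduce the two theorems.

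Section \ref{S-tubes} is independent of sections \ref{S-functor} and \ref{S-middle}, and concerns the points of the Ziegler spectrum attached to tubes. If $T$ is the direct limit along a ray in a stable tube of lattices then, by \cite[\S 4]{Gregory}, its completion $T^*$ is its pure-injective hull. Question 1 of \cite{Gregory} asks whether $T^*$ is indecomposable, and it is shown there that this holds for the $2$-adic group ring of the Klein four group.

\medskip
\noindent
{\bfseries Theorem \ref{prufer}.} \textit{For every order in a separable algebra over a complete discrete valuation domain, and every ray in a stable tube, $T^*$ is indecomposable.}

\section{Preliminaries}\label{S-prelim}

Until the end of section \ref{S-middle}, $k$ is an algebraically closed field and $R$ is either $k$ or a complete discrete valuation domain with residue field $k$. We write $\pi$ for a generator of the maximal ideal of $R$, so $\pi=0$ if $R=k$. Let $\Lambda$ be an $R$-algebra which is free of finite rank over $R$. If $R\neq k$ then we assume that $Q\Lambda$ is separable over the field of fractions $Q$ of $R$.

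A \textbf{lattice} is a right $\Lambda$-module $M$ which is free of finite rank, $\rk M$, over $R$. We write $\Latt_\Lambda$ for the category of lattices and $\Tf_\Lambda$ for the category of $R$-torsion-free modules. When $R=k$, these are the categories of finite-dimensional modules and of all modules. The functor $(-)^\dagger:=\Hom_R(-,R)$ is a duality between right and left lattices. The \textbf{injective} lattices are those in $\add\Lambda^\dagger$.

The category $\Latt_\Lambda$ is Krull-Schmidt and has almost split sequences. We use the following standard facts; see \cite[Chapters IV, V, VII]{ARS} for algebras and \cite{Auslander,RS} for orders.

\begin{enumerate}
\item[(A)] For indecomposable $V,W$, the number of arrows $V\to W$ in the Auslander-Reiten quiver is the dimension of $\Irr(V,W):=\rad(V,W)/\rad^2(V,W)$. Any maps representing bases of the spaces $\Irr(V,W)$, as $W$ varies, are the components of a minimal left almost split map from $V$, and conversely. The dual statement also holds.
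\item[(B)] If $V$ is indecomposable injective and $V\to E$ is minimal left almost split then $\rk E\leq\rk V$. The dual statement holds for projectives.
\item[(C)] Let $0\to L\to M\to C\to 0$ be an exact sequence of lattices and let $N$ be indecomposable and not projective. Then $\Hom(N,M)\to\Hom(N,C)$ is surjective if and only if $\Hom(M,\tau N)\to\Hom(L,\tau N)$ is surjective. This follows from Auslander's defect formula.
\item[(D)] If $\psi$ is a map of lattices and $\Hom(\psi,\Lambda^\dagger)$ is surjective then $\psi$ is injective and its cokernel is a lattice. This is because $\Hom(\psi,\Lambda^\dagger)=\psi^\dagger$.
\end{enumerate}

If there is an arrow $V\to W$ then we call $W$ an \textbf{immediate successor} of $V$. We always count immediate successors with multiplicity. An indecomposable $V$ is \textbf{right stable} if $\tau^{-n}V$ is defined for all $n\geq0$, \textbf{stable} if it is defined for all $n\in\Z$, and \textbf{periodic} if $\tau^{-n}V\cong V$ for some $n>0$. For right stable $V,W$, the numbers of arrows $V\to W$, $W\to\tau^{-1}V$ and $\tau^{-1}V\to\tau^{-1}W$ are equal.

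We now say what we need about tameness. Lift elements of $k$ to $R$ by their multiplicative representatives. When $R\neq k$, expansion in powers of $\pi$ identifies $R/\pi^bR$ with $k^b$, and the ring operations become constructible maps. A \textbf{family} of rank $r$ is a collection $(M_s)_{s\in S}$ of lattices of rank $r$, indexed by a constructible set $S$ over $k$, such that for every $b$ the module $M_s/M_s\pi^b$ is given by matrices depending constructibly on $s$. By Maranda's theorem \cite[30.14]{CR}, there is a $b$ such that two lattices are isomorphic as soon as they are isomorphic modulo $\pi^b$. So, by Chevalley's theorem, the set $\{(s,t)\mid M_s\cong M'_t\}$ is constructible for any two families.

\begin{definition}
We say $\Lambda$ is \textbf{tame} if, for each $r$, all indecomposable lattices of rank $r$ occur, up to isomorphism, in finitely many families indexed by sets of dimension at most one.
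\end{definition}

This condition is left-right symmetric. It holds for algebras which are tame in the sense of Drozd \cite{Drozd} and for orders over $k[[\pi]]$ which are tame in the sense of Drozd and Greuel \cite{DG}.

\begin{lemma}\label{count}
Suppose that $\Lambda$ is tame. Let $(M_s)_{s\in S}$ be a family of rank $r$ such that $\dim\{s\in S\mid M_s\cong M\}\leq c$ for every lattice $M$. Then $\dim S\leq r+c$.
\end{lemma}
\begin{proof}
Taking direct sums and disjoint unions, we get a family $(M'_t)_{t\in S'}$ with $\dim S'\leq r$ which contains every lattice of rank $r$. The constructible set $\{(s,t)\mid M_s\cong M'_t\}$ projects onto $S$, and its fibres over $S'$ have dimension at most $c$.
\end{proof}

We finish this section with conventions on quivers. Let $\Delta$ be a finite connected quiver without oriented cycles. A $k\Delta$-module $X$ consists of vector spaces $X_i$ and linear maps $X_a:X_j\to X_i$, one for each arrow $a:i\to j$. So the projective module $P_i$ has as a basis the paths ending at $i$, and $a$ induces a map $P_i\to P_j$. The standard resolution of $X$ is
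\begin{equation}\label{standard}
0\to\bigoplus_{a:i\to j}P_i\otimes X_j\xrightarrow{\ a\otimes1-1\otimes X_a\ }\bigoplus_iP_i\otimes X_i\to X\to0.
\end{equation}
The Tits form is $q(\mathbf d):=\sum_id_i^2-\sum_{a:i\to j}d_id_j$. We call $\Delta$ \textbf{wild} if it is neither Dynkin nor Euclidean. In that case there is an indecomposable module whose dimension vector has $q(\mathbf d)<0$ \cite{Kac}, and any such module is regular. We write $\tau_\Delta$ for the Auslander-Reiten translation of $k\Delta$. It is an autoequivalence of the category of regular modules and preserves the value of $q$.

\begin{theorem}[{\cite[1.1]{Kerner}}]\label{kerner}
If $\Delta$ is wild and $K,X$ are finite-dimensional regular $k\Delta$-modules then $\Hom(\tau_\Delta^mK,X)=0$ for all sufficiently large $m$.
\end{theorem}

\section{The functor attached to a partial section}\label{S-functor}

In this section $\Lambda$ is not assumed to be tame, except in \ref{nowild}.

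\begin{definition}
A \textbf{partial section} is a finite connected full subquiver $\Delta$ of the Auslander-Reiten quiver, without oriented cycles, such that
\begin{enumerate}
\item its vertices $T_1,\dots,T_r$ are right stable, not periodic and in distinct $\tau$-orbits, and
\item every arrow between members of $\mcal T:=\{\tau^{-n}T_i\mid n\geq0,\ 1\leq i\leq r\}$ has the form $\tau^{-n}T_i\to\tau^{-n}T_j$ or $\tau^{-n}T_j\to\tau^{-n-1}T_i$.
\end{enumerate}
\end{definition}

There is no condition on the rest of the component containing $\Delta$, or on maps between the $T_i$ which are not irreducible.

Fix a partial section $\Delta$ and number its vertices so that $i<j$ for every arrow $a:i\to j$. Choose maps $f_a:T_i\to T_j$ representing bases of the spaces $\Irr(T_i,T_j)$. For a class $\mcal W$ of indecomposable lattices, write $\Hom_{\mcal W}(M,N)$ for $\Hom(M,N)$ modulo the maps which factor through $\add\mcal W$.

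\begin{lemma}\label{mesh}
Let $0\to V\xrightarrow{f}E\to V'\to0$ be almost split and suppose that $V\notin\mcal W$. For every indecomposable $N$, the sequence
\[\Hom_{\mcal W}(V',N)\to\Hom_{\mcal W}(E,N)\to\Hom_{\mcal W}(V,N)\]
is exact. The cokernel of the second map is $k$ if $N\cong V$ and is zero otherwise.
\end{lemma}
\begin{proof}
Since $V\notin\mcal W$, every map from $V$ to $\add\mcal W$ factors through $f$. So the cokernel is that of $\Hom(f,N)$, which is as stated.

Suppose $g:E\to N$ and $gf=hu$, where $u:V\to W$ and $W\in\add\mcal W$. Write $u=u'f$. Then $(g-hu')f=0$, so $g-hu'$ factors through $V'$.
\end{proof}

\begin{lemma}\label{pathalgebra}
Let $\mcal W$ be the class of all indecomposable lattices other than $T_1,\dots,T_r$. Then $\Hom_{\mcal W}(T_i,T_l)$ is a $k$-vector space, with a basis given by the composites of the $f_a$ along the paths from $i$ to $l$ in $\Delta$.
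\end{lemma}
\begin{proof}
Since $\tau^{-1}T_i\in\mcal W$, \ref{mesh} shows that the $f_a$ induce an injective map
\[\bigoplus_{a:i\to j}\Hom_{\mcal W}(T_j,T_l)\to\Hom_{\mcal W}(T_i,T_l).\]
Its cokernel is $k$ if $i=l$ and is zero otherwise. The result follows by descending induction on $i$. Note that the left hand side is zero when $i=l$.
\end{proof}

Let $\mcal U$ be the class of immediate successors of members of $\mcal T$ which are not themselves in $\mcal T$. For a lattice $N$, define a finite-dimensional $k\Delta$-module $K(N)$ by
\[K(N)_i:=k\otimes_R\Hom_{\mcal U}(T_i,N),\]
where $a$ acts by composition with $f_a$.

\begin{lemma}\label{nopreproj}
If $N$ is indecomposable and $N\notin\mcal T$ then $K(N)$ has no non-zero preprojective direct summand.
\end{lemma}
\begin{proof}
List $\mcal T$ as $T_1,T_2,\dots$ by setting $T_{p+r}:=\tau^{-1}T_p$. Let $\Delta_p$ be the full subquiver on $T_p,\dots,T_{p+r-1}$. Then $T_p$ is a source of $\Delta_p$, and all its immediate successors in $\mcal T$ lie in $\Delta_p$. The quiver $\Delta_{p+1}$ is obtained from $\Delta_p$ by reversing the arrows at $p$ and renaming that vertex $p+r$.

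We choose irreducible maps for the arrows of each $\Delta_p$ inductively. By (A), those chosen for the arrows starting at $p$ are components of the first map of an almost split sequence
\[0\to T_p\to\Big(\bigoplus_{a:p\to j}T_j\Big)\oplus U\to T_{p+r}\to0\]
with $U\in\add\mcal U$. Use the components of the second map for the arrows ending at $p+r$. The spaces $K_j:=k\otimes_R\Hom_{\mcal U}(T_j,N)$, for $p\leq j<p+r$, now form a $k\Delta_p$-module $K^{(p)}$, and $K^{(1)}=K(N)$. By \ref{mesh} and right exactness of $k\otimes_R-$, the sequence
\begin{equation}\label{knit}
K_{p+r}\to\bigoplus_{a:p\to j}K_j\to K_p\to0
\end{equation}
is exact.

Let $S^{(p)}$ be the simple projective $k\Delta_p$-module at $p$. Let $\sigma_p$ be the reflection functor from $k\Delta_p$-modules to $k\Delta_{p+1}$-modules, which replaces $X_p$ by the kernel of $\bigoplus_{a:p\to j}X_j\to X_p$. By \cite{BGP}, $\sigma_p$ kills $S^{(p)}$ and is fully faithful on modules with no summand $S^{(p)}$. Moreover, each preprojective $k\Delta$-module is killed by $\sigma_m\cdots\sigma_1$ for some $m$. The sequence \eqref{knit} says that $\Hom(K^{(p)},S^{(p)})=0$ and that there is an epimorphism $K^{(p+1)}\to\sigma_pK^{(p)}$.

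Suppose that $P$ is indecomposable and $\Hom(K^{(p)},P)\neq0$. Then $P\not\cong S^{(p)}$. So $\sigma_pP$ is indecomposable and $\Hom(\sigma_pK^{(p)},\sigma_pP)\neq0$. Hence $\Hom(K^{(p+1)},\sigma_pP)\neq0$. By induction, if $P$ is an indecomposable summand of $K(N)$ then $\sigma_m\cdots\sigma_1P\neq0$ for all $m$. Thus $P$ is not preprojective.
\end{proof}

\begin{theorem}\label{functor}
Let $\Delta$ be a partial section. There exist an interpretation functor $I:\Tf_\Lambda\to\Mod\text{-}k\Delta$, a finite-dimensional $k\Delta$-module $K$ with no non-zero preprojective summand, and a constant $c$ with the following properties.
\begin{enumerate}
\item For each finite-dimensional $k\Delta$-module $X$ with $\Ext^1(X,K)=0$ there is a lattice $C_X$ such that $IC_X\cong X$ and $\rk C_X\leq c\dim X$.
\item For each dimension vector $\mathbf d$, the lattices $C_X$ form a family indexed by the open subset $\{X\mid\Ext^1(X,K)=0\}$ of the representation space of $\mathbf d$.
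\end{enumerate}
\end{theorem}
\begin{proof}
We first define $K$. Let $\mcal U_n$ be the finite set of members of $\mcal U$ which are immediate successors of some $\tau^{-m}T_i$ with $0\leq m\leq n$. Let $\mcal E$ consist of the indecomposable injective lattices together with the lattices $\tau W$, for non-projective $W$ in $\{T_1,\dots,T_r\}\cup\mcal U_0$. Then $\mcal E$ is finite. It is disjoint from $\mcal T$, by condition (1) in the definition of a partial section and because $\tau W\in\mcal T$ implies $W\in\mcal T$. So, by \ref{nopreproj},
\[K:=\bigoplus_{N\in\mcal E}K(N)\]
has no non-zero preprojective summand.

Next we define $I$. The $R$-modules $\Hom(T_i,N)$ are noetherian. So we may fix $n$ such that, for $1\leq i\leq r$ and $N\in\mcal E$, every map $T_i\to N$ which factors through $\add\mcal U$ factors through $\add\mcal U_n$. Let $Y$ be the direct sum of $T_1,\dots,T_r$ and the members of $\mcal U_n$. Then
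\begin{equation}\label{closure}
\tau W\in\mcal U_n\cup\mcal E\quad\text{for each non-projective indecomposable summand $W$ of $Y$.}
\end{equation}
Indeed, this is clear for the $T_i$ and for $W\in\mcal U_0$. If $W\in\mcal U$ is an immediate successor of $\tau^{-m}T_i$ with $1\leq m\leq n$, then $\tau W$ is an immediate successor of $\tau^{-m+1}T_i$ and is not in $\mcal T$.

Let $\Gamma:=\End Y$. By \ref{pathalgebra}, factoring out the maps through $\add\mcal W$, with $\mcal W$ as in that lemma, gives a surjective ring homomorphism $\Gamma\to k\Delta$. Define
\[IM:=\Hom(Y,M)\otimes_\Gamma k\Delta.\]
This commutes with products and direct limits, since $Y$ is finitely presented over $\Lambda$ and $k\Delta$ is finitely presented over $\Gamma$. We have $IT_i=P_i$, $If_a=a$ and $IW=0$ for $W\in\mcal U_n$.

We now construct $C_X$. For each $i$, fix a map $u_i:T_i\to U_i$ with $U_i\in\add\mcal U_n$ through which every map from $T_i$ to $\add\mcal U_n$ factors. Such a map exists because $\mcal U_n$ is finite. Let $X$ be a $k\Delta$-module with $X_i=k^{d_i}$, and lift the matrices $X_a$ entrywise to matrices $\widetilde X_a$ over $R$. Put
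\[L:=\bigoplus_{a:i\to j}T_i\otimes_RR^{d_j},\qquad M:=\bigoplus_iT_i\otimes_RR^{d_i},\qquad U:=\bigoplus_{a:i\to j}U_i\otimes_RR^{d_j}.\]
Let $\varphi_X:L\to M$ be $f_a\otimes1-1\otimes\widetilde X_a$ on the summand indexed by $a$, and let $u:L\to U$ be given by the $u_i$. Set
\[\psi_X:=(\varphi_X,u):L\to M\oplus U\]
and let $C_X$ be its cokernel. Note that $I\psi_X$ is the first map in \eqref{standard}.

Suppose that $\Ext^1(X,K)=0$. We claim that $\Hom(\psi_X,N)$ is surjective for all $N\in\mcal U_n\cup\mcal E$. For any $N$, the image of $\Hom(u,N)$ consists of exactly the maps $L\to N$ which factor through $\add\mcal U_n$. This proves the claim for $N\in\mcal U_n$. For $N\in\mcal E$ it shows, by the choice of $n$, that $\Hom(\psi_X,N)$ has the same cokernel as $\Hom_{\mcal U}(\varphi_X,N)$. After applying $k\otimes_R-$, the latter map becomes
\[\bigoplus_i\Hom_k(X_i,K(N)_i)\to\bigoplus_{a:i\to j}\Hom_k(X_j,K(N)_i),\]
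the map obtained by applying $\Hom(-,K(N))$ to \eqref{standard}. Its cokernel is $\Ext^1(X,K(N))=0$. The claim follows by Nakayama's lemma.

Since $\mcal E$ contains the indecomposable injectives, (D) shows that
\[0\to L\xrightarrow{\psi_X}M\oplus U\to C_X\to0\]
is an exact sequence of lattices. By the claim, \eqref{closure} and (C), it stays exact under $\Hom(Y,-)$. Therefore $IC_X$ is the cokernel of $I\psi_X$, which is $X$.

The rank of $M\oplus U$ is linear in $\mathbf d$, which gives the constant $c$. Finally, for fixed $\mathbf d$, the lattices $L$ and $M\oplus U$ are fixed, and $\psi_X$ is an $R$-split embedding whose reduction modulo each $\pi^b$ depends constructibly on $X$. This proves (2).
\end{proof}

\begin{theorem}\label{nowild}
If $\Lambda$ is tame then every partial section is a Dynkin or Euclidean quiver.
\end{theorem}
\begin{proof}
Suppose that $\Delta$ is a wild partial section and take $I,K,c$ as in \ref{functor}. Let $X'$ be a regular $k\Delta$-module on whose dimension vector $q$ is negative. The space $\Ext^1(\tau_\Delta^{-m-1}X',K)$ is dual to $\Hom(K,\tau_\Delta^{-m}X')$. Now $K$ is the direct sum of a regular module and a preinjective module, and preinjective modules have no non-zero maps to regular modules. So, by \ref{kerner}, this space is zero for large $m$. Thus there is a module $X$, of dimension vector $\mathbf d$ say, with $q(\mathbf d)<0$ and $\Ext^1(X,K)=0$.

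For $l\geq1$, let $S_l$ be the open set of modules of dimension vector $l\mathbf d$ on which $\Ext^1(-,K)$ vanishes. It contains $X^l$, so $\dim S_l=l^2\sum_{a:i\to j}d_id_j$. By \ref{functor}, $S_l$ indexes a family of lattices of rank at most $cl\dim X$, in which isomorphic lattices come from isomorphic $k\Delta$-modules. An isomorphism class of $k\Delta$-modules in $S_l$ has dimension at most $l^2\sum_id_i^2$. So \ref{count} gives
\[-l^2q(\mathbf d)\leq cl\dim X,\]
which is false for large $l$.
\end{proof}

\section{Middle terms and components}\label{S-middle}

In order to apply \ref{nowild}, we need to find partial sections. For Artin algebras the next lemma can be deduced from Liu's description of semi-stable components \cite{LiuSemi}. We give a direct proof which also covers orders.

\begin{lemma}\label{findsection}
Let $\mcal O$ be a connected full subquiver of the Auslander-Reiten quiver which is a union of finitely many right stable non-periodic $\tau$-orbits. If some vertex of $\mcal O$ has at least three immediate successors in $\mcal O$, then there is a partial section consisting of one vertex from each of these orbits.
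\end{lemma}
\begin{proof}
Extend each orbit which starts at a projective formally to the left, and extend the arrows by translation. This gives a connected stable translation quiver $\Omega$ which contains $\mcal O$ as a full subquiver. For each vertex $V$ of $\Omega$, $\tau^{-t}V\in\mcal O$ for large $t$.

We show that $\Omega$ has no oriented cycle. Suppose it has one. Among all paths of positive length from a vertex $V$ to $\tau^jV$, for any $V$ and any $j\geq0$, choose a shortest one
\[V_0\to V_1\to\dots\to V_n=\tau^jV_0.\]
Extend it in both directions by $V_{i+n}:=\tau^jV_i$. Then $V_{i+1}\neq\tau^{-1}V_{i-1}$ for all $i$. Indeed, if $n\leq2$ then equality would make an orbit periodic, and if $n\geq3$ then it would give a path of length $n-2$ from $V_{i+1}$ to $\tau^{j+1}V_{i+1}$.

So $V_{i+1}$ and $\tau^{-1}V_{i-1}$ are distinct immediate successors of $V_i$. If no $V_i$ had a third then, by connectedness, every vertex of $\Omega$ would have exactly two. Hence some $V_i$ has a third.

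For each $i$ and all sufficiently large $t$, put $r_i^t:=\rk\tau^{-t}V_i$ and $e_i^t:=r_i^{t+1}-r_{i+1}^t$. The almost split sequence starting at $\tau^{-t}V_i$ gives
\[r_i^t+r_i^{t+1}\geq r_{i+1}^t+r_{i-1}^{t+1},\]
that is, $e_i^t\geq e_{i-1}^t$. The inequality is strict for at least one of any $n$ consecutive values of $i$. Therefore $e_i^{t-j}=e_{i+n}^t>e_i^t$. So $j>0$, and $e_i^t\to-\infty$ as $t\to\infty$. Thus, for all large $t$,
\[r_0^{t+n}<r_1^{t+n-1}<\dots<r_n^t=r_0^{t-j}.\]
This gives an infinite decreasing sequence of positive integers, a contradiction.

Now fix a vertex $V$ and consider the set of ends of paths in $\Omega$ starting at $V$. This set is closed under $\tau^{-1}$ and, by connectedness, meets every orbit. It contains no whole orbit. Otherwise it would contain $\tau^jV$ for some $j>0$, and $\Omega$ would have an oriented cycle. So it meets the $i$th orbit in $\{\tau^{-n}T_i\mid n\geq0\}$ for some vertex $T_i$.

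If $T_i\to\tau^{-m}T_l$ is an arrow then $m\geq0$. There is then also an arrow $T_l\to\tau^{m-1}T_i$, so $m\leq1$. Hence, for large $t$, the vertices $\tau^{-t}T_i$ form a partial section.
\end{proof}

The rank estimates in the next proof are of the kind used in \cite{LiuASS}.

\begin{lemma}\label{five}
Let $Y_1\oplus\dots\oplus Y_5$ be a direct summand of the middle term of an almost split sequence ending at $Z$, with each $Y_i$ indecomposable and not injective. If $\sum_{i=1}^4\rk Y_i\leq2\rk Z$ then $\Lambda$ is not tame.
\end{lemma}
\begin{proof}
Put $z:=\rk Z$, $y_i:=\rk Y_i$ and $y_i':=\rk\tau^{-1}Y_i$. The almost split sequence starting at $Y_i$ gives $y_i'\geq z-y_i$. Hence $y_1'+\dots+y_4'\geq2z$, and any three of $y_1',\dots,y_4'$ have sum at least $z$. Since $y_5'>0$, the sum of all five $y_i'$ exceeds $2z$ and the sum of any four exceeds $z$.

The lattice $\bigoplus_i\tau^{-1}Y_i$ is a summand of the target of the minimal left almost split map from $Z$. So, by (B), $Z$ is not injective, and
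\[z':=\rk\tau^{-1}Z\geq\sum_{i=1}^5y_i'-z.\]
Therefore $z'>z$ and $z'>y_i'$ for each $i$. As there is an arrow $\tau^{-1}Y_i\to\tau^{-1}Z$, (B) shows that $\tau^{-1}Y_i$ is not injective. Also $\sum_iy_i'\leq z+z'<2z'$. So the hypotheses of the lemma hold again for the $\tau^{-1}Y_i$ and $\tau^{-1}Z$.

By induction, $Z$ and the $Y_i$ are right stable and the ranks of the $\tau^{-n}Z$ strictly increase. In particular $Z$ is not periodic. Neither is any $Y_i$, since a lattice has only finitely many immediate successors. By \ref{findsection}, the orbits of $Z,Y_1,\dots,Y_5$ have a partial section $\Delta$. The vertex of $\Delta$ in the orbit of $Z$ meets at least five arrows, so $\Delta$ is wild. Now apply \ref{nowild}.
\end{proof}

\begin{theorem}\label{brenner}
Suppose that $\Lambda$ is tame and let
$0\to X\to Y_1\oplus\dots\oplus Y_s\to Z\to 0$
be an almost split sequence with each $Y_i$ indecomposable. Then $s\leq 5$. If $s=5$ then exactly one $Y_i$ is projective-injective.
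\end{theorem}
\begin{proof}
Suppose that $s\geq5$. Applying $(-)^\dagger$ if necessary, we may assume that $\rk X\leq\rk Z$. Then $\sum_i\rk Y_i\leq2\rk Z$. So, by \ref{five}, at most four of the $Y_i$ are not injective. By (B), an injective $Y_i$ has rank at least $\rk Z$, so at most one is injective. Thus $s=5$, and we may assume that $Y_5$ is the only injective one.

Since $\rk Y_5\geq\rk Z$, we have $\sum_{i=1}^4\rk Y_i\leq\rk X$. So each of $Y_1,\dots,Y_4$ has rank less than $\rk X$ and, by (B), is not projective. If $Y_5$ were not projective then the dual of \ref{five} would show that $\Lambda$ is not tame.
\end{proof}

The bound is attained. Let $\Lambda$ be the incidence algebra of the poset with a least element, a greatest element and four incomparable elements between them. It has an indecomposable projective-injective module $P$ for which $\rad P/\operatorname{soc}P$ is a sum of four simple modules. So the almost split sequence starting at $\rad P$ has five middle terms. All other indecomposables are modules over $\Lambda/\rad^2\Lambda$. The separated quiver of this algebra consists of two copies of $\widetilde D_4$ and two isolated points, so $\Lambda$ is tame.

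We turn to components. A \textbf{stable component} is a connected component of the full subquiver on the stable lattices. We need three known results.

\begin{enumerate}
\item[(E)] A component of the Auslander-Reiten quiver on which the rank is bounded is finite and contains a projective (\cite[VI.1.4]{ARS}, \cite{Wiedemann}).
\item[(F)] A stable component containing a periodic lattice is a stable tube, or is a finite quotient of $\Z\Delta$ with $\Delta$ Dynkin \cite{HPR}.
\item[(G)] Suppose that a connected stable translation quiver without periodic vertices or loops has a subadditive function with positive integer values. Then either the function is additive and bounded, or the quiver is $\Z\Delta$ with $\Delta$ locally finite and without oriented cycles \cite{Zhang}.
\end{enumerate}

A stable non-periodic lattice $V$ has no loop. Otherwise, comparing ranks, the almost split sequence starting at $V$ would have middle term $V\oplus\tau^{-1}V$, and would split by \cite{Miyata}.

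\begin{theorem}\label{components}
Suppose that $\Lambda$ is tame.
\begin{enumerate}
\item Every stable component without periodic lattices is isomorphic to $\Z\Delta$, where $\Delta$ is Dynkin, Euclidean or of type $A_\infty$, $A_\infty^\infty$ or $D_\infty$.
\item Every regular component is a stable tube or is isomorphic to $\Z A_\infty$, $\Z A_\infty^\infty$ or $\Z D_\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The rank is subadditive on a stable component $\mcal C$. If it is additive then $\mcal C$ is a regular component, so by (E) the rank is unbounded. Thus $\mcal C\cong\Z\Delta$ by (G). Every finite connected full subquiver of $\Delta$ is a partial section, and so is Dynkin or Euclidean by \ref{nowild}. If $\Delta$ is infinite then each of these subquivers is properly contained in another, so all of them are Dynkin. This forces $\Delta$ to be of type $A_\infty$, $A_\infty^\infty$ or $D_\infty$.

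(2) By (E) and (F), a regular component containing a periodic lattice is a stable tube. So, by (1) and (E), it is enough to show that a positive additive function on $\Z\Delta$ is bounded when $\Delta$ is Dynkin or Euclidean. Its values on successive copies of $\Delta$ form an orbit $(\Phi^n\mathbf x)_{n\in\Z}$ of a Coxeter transformation $\Phi$. For these quivers, $(\Phi^m-1)^2=0$ for some $m\geq1$. Thus $\Phi^{mn}\mathbf x=\mathbf x+n(\Phi^m-1)\mathbf x$. This is positive for all $n\in\Z$, so $\Phi^m\mathbf x=\mathbf x$.
\end{proof}

\begin{cor}
If $\Lambda$ is tame then, outside finitely many $\tau$-orbits, the almost split sequence ending at an indecomposable lattice has at most three middle terms.
\end{cor}
\begin{proof}
Only finitely many orbits are not stable, since each such orbit contains a projective or an injective. A stable orbit adjacent to one of these contains a neighbour of a projective or an injective, so there are only finitely many such orbits too. Let $Z$ lie in none of these orbits, and suppose that its almost split sequence has at least four middle terms. By (F) and \ref{components}(1), the stable component of $Z$ is $\Z\widetilde D_4$. By \ref{components}(2) it is not regular, so it contains one of the orbits already excluded. Hence there are finitely many such components, each with five orbits.
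\end{proof}

The construction in section \ref{S-functor} gives no information about components of type $\Z A_\infty$, all of whose partial sections are Dynkin. So we leave the following open.

\begin{question}
Can a tame algebra or order have a regular component isomorphic to $\Z A_\infty$?
\end{question}

\section{Pure-injectives attached to tubes}\label{S-tubes}

Throughout this section, $R$ is a complete discrete valuation domain with arbitrary residue field, and $\Lambda$ is any $R$-order with $Q\Lambda$ separable. We write $M^*$ for $\varprojlim M/M\pi^n$.

Let $S_1\subseteq S_2\subseteq\cdots$ be a ray of irreducible monomorphisms in a stable tube and let $T$ be its union. Extending the ray downwards does not change $T$, so we assume that $S_1$ is on the mouth. By \cite[\S 4]{Gregory}, $T\to T^*$ is a pure-injective hull. Put $S_j':=S_{j+1}/S_1$. The usual induction from the mouth shows that the natural sequences
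\begin{equation}\label{tube}
0\to S_j\to S_{j+1}\oplus S_{j-1}'\to S_j'\to0
\end{equation}
are almost split. In particular, $S_1'\subseteq S_2'\subseteq\cdots$ is another such ray, with union $T':=T/S_1$. As $S_1$ is complete and $T'$ is torsion-free, $T'^*=T^*/S_1$. Write $\iota:S_1\to T^*$ and $\iota':S_1'\to T'^*$ for the inclusions and $p:T^*\to T'^*$ for the projection.

\begin{lemma}\label{dichotomy}
Let $h:S_1\to L$ be a map of lattices. Either $h$ extends to every $S_j$, or for some $j$ it extends to a split monomorphism $S_j\to L$. In the second case $h$ does not extend to $S_{j+1}$.
\end{lemma}
\begin{proof}
If an extension of $h$ to $S_j$ is not a split monomorphism then it factors through the first map in \eqref{tube}. Since $S_j\to S_{j-1}'$ kills $S_1$, it follows that $h$ extends to $S_{j+1}$. This proves the first statement.

If $h$ extended both to a split monomorphism on $S_j$ and to $S_{j+1}$, then some endomorphism of $S_j$ factoring through $S_{j+1}$ would fix $S_1$ pointwise. This is impossible, since such an endomorphism is in $\rad\End S_j$.
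\end{proof}

Call a map from $S_1$ to a torsion-free module \textbf{negligible} if it factors through a map of lattices $S_1\to L$ which extends to every $S_j$. A sum of negligible maps is negligible. We use the same word for maps from $S_1'$, with respect to its ray. By the pp-type of a map from $S_1$ we mean the pp-type of the image of a fixed generating tuple.

\begin{lemma}\label{negligible}
\begin{enumerate}
\item The map $\iota$ is not negligible.
\item If $f\in\End T^*$ and $f\iota$ is not negligible then $f\iota$ and $\iota$ have the same pp-type.
\item For every $g:S_1'\to T^*$, the map $pg$ is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose $\iota$ factors through a map of lattices $h:S_1\to L$. Since $T$ is pure in $T^*$, so does $S_1\to T$, and hence so does $S_1\to S_j$ for some $j$. By \ref{dichotomy}, $h$ does not extend to $S_{j+1}$.

(2) Let $\varphi$ be in the pp-type of $f\iota$. Then $f\iota$ factors through a map of lattices $h:S_1\to L$ whose pp-type contains $\varphi$. By hypothesis and \ref{dichotomy}, $h$ extends to a split monomorphism $S_j\to L$. So $\iota$ factors through $h$, and $\varphi$ is in the pp-type of $\iota$. The other inclusion is clear.

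(3) We have $T^*/T^*\pi^n=T/T\pi^n$ for all $n$. So Maranda's lifting lemma \cite[3.1]{Gregory} allows us to write $g=g_0+\pi g_1$, where $g_0$ has image in some $S_{j+1}$ with $j\geq1$. Multiplication by $\pi$ on $S_1'$ extends to every $S_l'$ by \ref{dichotomy}. Hence $\pi pg_1$ is negligible.

The map $g_0:S_1'\to S_{j+1}$ extends to $S_{j+1}'$ in both cases of \ref{dichotomy}, because $S_l'\cong S_{j+1}$ implies $l=j+1$. So $pg_0:S_1'\to S_j'$ extends to $S_{j+1}'$. By \ref{dichotomy} again, it extends to every $S_l'$.
\end{proof}

\begin{theorem}\label{prufer}
The module $T^*$ is indecomposable.
\end{theorem}
\begin{proof}
Let $T^*=A\oplus B$ and write $\iota=\iota_A+\iota_B$ accordingly. By \ref{negligible}(1), we may assume that $\iota_A$ is not negligible. By \ref{negligible}(2), the pp-type of $\iota_A$ is contained in that of $\iota_B$. Since $B$ is pure-injective, there is a map $u:A\to B$ with $u\iota_A=\iota_B$ \cite[4.3.9]{PSL}. Replacing $A$ by the graph of $u$, we may assume that $S_1\subseteq A$. Then
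\[T'^*=A/S_1\oplus pB\]
and $p$ is injective on $B$.

The projection $T^*\to B$ kills $S_1$, so its restriction to $S_2$ induces a map $g:S_1'\to B$. The component of $\iota'$ in $pB$ is $pg$, which is negligible by \ref{negligible}(3). So the component of $\iota'$ in $A/S_1$ is not negligible, and we may repeat the argument for $T'$.

By induction, for every $m$, $B$ maps isomorphically onto a direct summand of $T^*/S_m$. Hence the map $B/B\pi\to T/(S_m+T\pi)$ is injective for every $m$. But each element of $T/T\pi$ is zero in $T/(S_m+T\pi)$ for some $m$. So $B=B\pi$ and, since $T^*$ is $R$-reduced, $B=0$.
\end{proof}

\end{document}
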